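\documentclass{article}

\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amsthm, amssymb, enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\size}[1]{\lvert #1 \rvert}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}

\numberwithin{equation}{section}

\title{Strong approximation for almost all Markoff-type K3 surfaces\\ over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
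Let $\Gamma$ be the group generated by the three involutions and the evident symmetries of the K3 surface $\mathcal{W}_k : x^2+y^2+z^2+x^2y^2z^2 = kxyz$. For every odd $q$ and all but $O(q^{1-\delta})$ values of $k$, we determine every $\Gamma$-orbit on $\mathcal{W}_k(\mathbb{F}_q)$: apart from at most $1060$ explicit points, there is only one. The proof includes a classification of the finite orbits for transcendental $k$. We also show that on almost every $(2,2,2)$-surface over $\mathbb{F}_q$, the three involutions act transitively on the whole set of rational points.
\end{abstract}

\section{Introduction}

Let $\WW \subset (\PP^1)^3$ be cut out by a form of degree $(2,2,2)$. If $\WW$ contains no line parallel to a coordinate axis, then its three projections to $(\PP^1)^2$ are double covers, with deck transformations $\sigma_x,\sigma_y,\sigma_z$. These are the \emph{tri-involutive K3 (TIK3)} surfaces of Fuchs, Litman, Silverman and Tran \cite{FLST}, also known as Wehler surfaces. The problem of \emph{strong approximation} is to show that the involutions connect all the points of $\WW(\FF_q)$, except for a bounded number that lie in small orbits for algebraic reasons.

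The model is the Markoff surface $x^2+y^2+z^2=3xyz$. Baragar \cite{Baragar} conjectured in 1991 that its nonzero points modulo a prime $p$ form one orbit. Bourgain, Gamburd and Sarnak \cite{BGS} constructed a giant orbit for every $p$ and proved transitivity for almost all $p$. Chen \cite{Chen} extended this to all large $p$; see also \cite{Martin}, and \cite{KN} for related cubic surfaces. The construction of the giant orbit uses the fact that the coordinate fibers are conics with $p \pm 1$ points, so that the lengths of the cycles on them run over a small set of divisors. The fibers of a TIK3 surface are elliptic curves of varying orders, and \cite{FLST} gives an example in which the fiber-jumping argument of \cite{BGS} fails.

The main test case in \cite{FLST} is the family
\[
  \WW_k : x^2+y^2+z^2+x^2y^2z^2 = kxyz, \qquad k \neq 0.
\]
Let $\Gamma$ be generated by $\sigma_x$, the transpositions $\tau_{xy},\tau_{xz},\tau_{yz}$ of the coordinates, and the maps
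\[
  s_x(x,y,z) = (x,-y,-z), \qquad r_x(x,y,z) = (x,y^{-1},z^{-1}).
\]
Computations for small primes led to the following prediction.

\begin{conj}[\cite{FLST}, as formulated in \cite{OD}]\label{conj}
Let $q$ be odd. Then $\WW_k(\FF_q)$ has a $\Gamma$-orbit of size $q^2+o(q^2)$, unless $k^4=256$ and $q \equiv 1$ mod $8$, in which case it has two of size $\frac12 q^2+o(q^2)$.
\end{conj}

O'Dorney \cite{OD} accounted for the splitting in the special case by means of an invariant double cover. Neither paper constructs an orbit of positive density. We prove that for almost all $k$, much more than the conjecture is true: the complement of the large orbit is an explicit set of bounded size (Theorem \ref{main}). For almost all TIK3 surfaces the complement is empty (Theorem \ref{general}). Our proofs average over the parameters, so they do not decide Conjecture \ref{conj} for a prescribed value of $k$.

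\section{Main theorem}

All fields have characteristic different from $2$, and $i$ is a square root of $-1$ in an algebraic closure. Implied constants are absolute, except that they may depend on $\epsilon>0$ when it appears.

Let $\E_k$ be the union of the $\Gamma$-orbits of the following geometric points of $\WW_k$, where $\zeta \in \{1,i\}$.
\begin{center}
\begin{tabular}{clll}
 & Point & Conditions & Size of orbit, $k$ transcendental \\ \hline
(1) & $(0,0,0)$ & & $4$ \\
(2) & $(0,1,i)$ & & $48$ \\
(3) & $(\zeta,\zeta,t)$ & $2t^2-k\zeta^2t+2\zeta^2=0$ & $24$ for each $\zeta$ \\
(4) & $(0,t,it)$ & $t^4-\zeta kt^2-1=0$ & $192$ for each $\zeta$ \\
(5) & $(t_1,t_2,t_3)$ & $t^4-kt-1=\prod_{j=1}^4(t-t_j)$ & $384$ \\
(6) & $(1,t,t')$ & $k^2t^2(1+t^4)=2(1-t^4)^2$, & $192$ \\
 & & $(t+1/t)(t'+1/t')=k$ &
\end{tabular}
\end{center}
Every $\E_k$ is a specialization of the set for transcendental $k$, so $\size{\E_k} \le 1060$.

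\begin{thm}\label{main}
There is an absolute constant $\delta>0$ such that, for every odd prime power $q$ and all but $O(q^{1-\delta})$ values $k \in \FF_q^\times$, the group $\Gamma$ acts transitively on $\WW_k(\FF_q)\setminus \E_k$.
\end{thm}

Some values of $k$ must be excluded, by \cite{OD}. The set $\E_k$ enters through the next result.

\begin{thm}\label{finite}
Let $k$ be transcendental over a prime field $F_0$ of characteristic different from $2$. Over the algebraic closure of $F_0(k)$, the surface $\WW_k$ has exactly eight finite $\Gamma$-orbits, namely those in the table.
\end{thm}

Several of these families were found in \cite{FLST}, for the smaller group that omits $r_x$. What we need is that the list is complete, in every odd characteristic. In characteristic zero, Cantat and Dujardin \cite{CD} have a general finiteness theorem for finite orbits.

One can also view $\WW_k$ as a single K3 surface over the global field $\FF_q(k)$. Theorem \ref{main} then gives strong approximation at a set of primes of density one, as \cite{BGS} does for the Markoff surface.

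\begin{cor}
Let $q \equiv 1$ mod $4$. For all but $O(q^{(1-\delta)d})$ primes of $\FF_q[k]$ of degree $d$, every point of $\WW_k$ over the residue field, outside $\E_k$, is the reduction of a point of $\Gamma\cdot(0,k,ik) \subset \WW_k(\FF_q(k))$.
\end{cor}

\begin{proof}
The point $(0,k,ik)$ is not in $\E_k$, so the same holds modulo all but $O(1)$ primes. Apply Theorem \ref{main} to $\FF_{q^d}$.
\end{proof}

Following \cite{BGS}, we treat small, intermediate and large orbits separately. Small orbits are controlled by Theorem \ref{finite}, which we prove by degenerating to $k=\infty$. For most $k$, an intermediate orbit would give a nearly extremal configuration of points and lines. Such a configuration comes from a subfield, and this can happen only for few $k$. Large orbits are joined using the Weil bound.

\subsection{The fibers}

Let $C_t$ be the fiber $x=t$ of $\WW_k$, and put
\[
  \lambda = \lambda(t) = t^2+t^{-2}-k^2/4.
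\]
The equation of $C_t$ has discriminant $-4t^2(y^4+\lambda y^2+1)$ with respect to $z$. Call $t$ \emph{smooth} if $t \ne 0,\infty$ and $\lambda \neq \pm2$; this excludes at most ten values. For smooth $t$, consider the elliptic curve
\[
  J_\lambda : W^2=Y^4-\lambda Y^2+1
\]
with origin $(0,1)$, and its point $R_t=(t,kt/2)$. The map $(t,k)\mapsto(\lambda,R_t)$ is a bijection onto the set of pairs $(\lambda,R)$ with $\lambda\ne\pm2$, $R \in J_\lambda$, $Y(R)\ne0,\infty$ and $W(R)\neq0$. The $j$-invariant of $J_\lambda$ has degree $6$ in $\lambda$, and Euler's addition formula reads
\begin{equation}\label{add}
  Y(P+P')=\frac{YW'+Y'W}{1-Y^2Y'^2}, \qquad\text{so that}\qquad Y(2R_t)=\frac{kt^2}{1-t^4}.
\end{equation}
The points of order $2$ are $e=(0,-1)$ and the two points at infinity. They are rational, and translation by them sends $Y$ to $-Y$ and to $\pm1/Y$. Also $e-(Y,W)=(Y,-W)$.

By \eqref{add}, the map
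\begin{equation}\label{iso}
  J_\lambda \to C_t, \qquad P \mapsto (y,z)=\big({-i}Y(P),\,-iY(P+R_t)\big)
\end{equation}
is an isomorphism, with inverse $Y=iy$, $W=i\big(2(1+t^2y^2)z-kty\big)/2t$. Replacing $i$ by $-i$ composes it with translation by $e$, so the resulting action of $J_\lambda$ on $C_t$ is defined over the ground field. Under \eqref{iso}, $\sigma_z$ becomes $P\mapsto e-P$, and $\tau_{yz}$ becomes $P\mapsto e-R_t-P$, while $s_x$ and $r_x$ generate the translations by $J_\lambda[2]$. Hence $\Gamma$ realizes all translations of $C_t$ by
\[
  H_t=\langle R_t\rangle+J_\lambda[2].
\]
Put $h(t)=\size{H_t}$ if $t$ is smooth, and $h(t)=1$ otherwise.

For a $\Gamma$-orbit $\OO$, we always write $A\subset\PP^1$ for the set of coordinates of its points. If $t\in A$ is smooth, then $\OO\cap C_t$ contains a coset of $H_t$. In particular $\size A\ge h(t)/2$.

\subsection{Small orbits}

We first check the table for transcendental $k$. On the fibers over $\{0,\infty\}$, $\{\pm1\}$ and $\{\pm i\}$, the involutions act on a coordinate by $y\mapsto -y$, $1/y$ and $-1/y$ respectively. This gives rows (1)--(3). Orbit (4) consists, up to permutation, of the $64$ points with $x\in\{i^jt^{\pm1}\}$ and $y=\pm ix^{\pm1}$; their third coordinate is $0$, $\infty$ or a fourth root of unity. In row (5), the identities $t_1^2+t_2^2+t_3^2=-t_4^2$ and $t_1t_2t_3=-1/t_4$ show that all $24$ ordered triples of distinct roots lie on $\WW_k$. They are permuted by the involutions, and each has $16$ images under sign changes and reciprocations.

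For row (6), put $\xi(t)=t^2+t^{-2}$, and let $T$ be the set of the eight $t$ with
\begin{equation}\label{T}
  2\xi^2-k^2\xi-8=0.
\end{equation}
The two roots satisfy $(\xi\pm2)(\xi'\pm2)=\pm k^2$. So a point with $x^4=1$ and $y\in T$ has $z\in T$, and $\xi(y)\xi(z)=-4$. The last relation says that $(y^2+z^2)/(1+y^2z^2)$, which is the product of $x$ and its image under $\sigma_x$, equals $\pm i$. These $64$ points and their permutations therefore form an orbit.

Now let $\OO$ be any finite orbit, in the setting of Theorem \ref{finite}. Then $R_t$ is torsion for every smooth $t\in A$. We use absolute values on $\overline{F_0(k)}$ that are trivial on $F_0$, and we write $f\approx g$ if $\size{f-g}<\size g$. A root of unity $\omega\approx1$ equals $1$.

If $\size\lambda>1$, then $J_\lambda$ is a Tate curve over the completion $\hat F$ \cite[Ch.~V]{Silverman}, and Jacobi's product for $\operatorname{sn}$ \cite[Chs.~21--22]{WW} takes the following form. There are $\varpi\in\hat F$ with $\size\varpi<1$ and $-4\lambda=\varpi^{-1}(1+O(\varpi^2))$, and an isomorphism $v\colon J_\lambda(\hat F)\to\hat F^\times/\varpi^{2\ZZ}$, such that $Y(P)^2=X(u(P))$. Here $u(P)=v(P)^2/\varpi^2\in\hat F^\times/\varpi^{4\ZZ}$ and
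\begin{equation}\label{tate}
  X(u)=\frac{u}{\varpi(1-u)^2}\prod_{n\ge1}\left(\frac{(1-\varpi^{4n-2}u)(1-\varpi^{4n-2}/u)}{(1-\varpi^{4n}u)(1-\varpi^{4n}/u)}\right)^2.
\end{equation}
We have $X(u)=X(1/u)=1/X(\varpi^2u)$. Also $\size{X(u)}=\size{u/\varpi}$ if $\size\varpi^2<\size u<1$, and $\size{X(u)}\ge\size\varpi^{-1}$ if $\size u=1$.

Fix an absolute value with $\size k>1$. For $\size k^{-1}<\size t<\size k$, define $\rho(t)\in(0,1)$ by $\size t=\size k^{1-2\rho(t)}$. Such a $t$ is smooth, with $\size\varpi=\size k^{-2}$. After replacing $v$ by $1/v$ if necessary, $u(R_t)$ has a representative of absolute value $\size\varpi^{2\rho(t)}$. If $t\in A$, it follows that $\rho(t)$ is rational.

The action of $\Gamma$ on absolute values is of the tropical Kummer type studied by Filip \cite{Filip}, and has many finite orbits. The obstruction appears at the next order.

\begin{lem}\label{first}
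Suppose that $(x,y,z)\in\OO$ and $(\rho(x),\rho(y),\rho(z))=(j_1,j_2,j_3)/M$, where the $j_l$ are positive integers with sum $M$. Then
\[
  \size{j_1x^2+j_2y^2+j_3z^2}<\max(\size x,\size y,\size z)^2.
\]
\end{lem}

\begin{proof}
Put $(\alpha_1,\alpha_2,\alpha_3)=(x^2,y^2,z^2)/k^2$ and $\mu=\max\size{\alpha_l}<1$. Here $O(\mu^2)$ denotes an element of absolute value at most $\mu^2$. The quantity $D=xyz/k$ is a unit, and the equation of $\WW_k$ is $D-D^2=\sum\alpha_l$. Hence $D=1-\sum\alpha_l+O(\mu^2)$.

Let $\varpi_l$ and $u_l$ be the values of $\varpi$ and $u(R_t)$ for $t=x,y,z$. Since $k^{-2}x^{-2}=\alpha_2\alpha_3/D^2=O(\mu^2)$, and likewise for $y$ and $z$, the definition of $\lambda$ and \eqref{tate} give
\[
  \varpi_l=k^{-2}\big(1+4\alpha_l+O(\mu^2)\big),\qquad u_l=\alpha_l\big(1+2\alpha_l+O(\mu^2)\big).
\]
As $\alpha_1\alpha_2\alpha_3=D^2k^{-4}$, we get $u_1u_2u_3=k^{-4}(1+O(\mu^2))$, and therefore
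\[
  \prod_l \varpi_l^{2j_l}u_l^{-M}=1+8\sum_l j_l\alpha_l+O(\mu^2).
\]
Each factor on the left is a unit that is torsion modulo $\varpi_l^{2\ZZ}$, hence a root of unity. So the product equals $1$, and $\size{\sum j_l\alpha_l}\le\mu^2<\mu$.
\end{proof}

From now on let $M$ be the largest denominator of $\rho(t)$, over those $t\in A$ for which it is defined. Put $M=1$ if there are none.

\begin{lem}\label{denom}
\begin{enumerate}[$($a$)$]
\item Let $x\in A$ have $\rho(x)=j/M$ in lowest terms. For each $0<j'<M$ there is a point $(x,y,z)\in\OO$ with $\rho(y)=j'/M$ and, if $j+j'<M$, with $\rho(z)=(M-j-j')/M$.
\item $M\le4$.
\item If $M\in\{3,4\}$, $x\in A$ and $\rho(x)=1/M$, then $2R_x$ has order $M$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $P$ run over a coset of $H_x$ that \eqref{iso} maps into $\OO$. Then
\begin{equation}\label{yz}
  y^2=-X(u(P)),\qquad z^2=-X\!\left(\frac{\varpi^2}{u(P)u(R_x)}\right),
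\end{equation}
and $u(P)$ runs over a coset of the group $G\subset\hat F^\times/\varpi^{4\ZZ}$ generated by $u(R_x)$ and $\varpi^2$. Write $\size{u(P)}=\size\varpi^{2\theta}$. Then $\theta$ runs over a coset of $\frac1M\ZZ$ in $\RR/2\ZZ$, and $\rho(y)=\theta$ whenever $0<\theta<1$. By the maximality of $M$ this coset misses $(0,1/M)$, so it is $\frac1M\ZZ$ itself. The claim about $z$ follows from \eqref{yz}.

(b) Suppose that $M\ge5$. By (a), some element of $A$ has $\rho=1/M$. Applying (a) to it gives a point with $(j_1,j_2,j_3)=(1,2,M-3)$. There $x$ is strictly the largest coordinate, contrary to Lemma \ref{first}.

(c) Let $n$ be the order of $2R_x$, that is, of $u(R_x)$ modulo $\varpi^{2\ZZ}$. Then $\size G=2n$, so the units in $G$ form a group of $n/M$ roots of unity. In particular $n/M\ne0$ in $F_0$. Take the point given by (a) for $j'=1$, and multiply $u(P)$ by one of these roots of unity $\omega$. By \eqref{yz} and Lemma \ref{first},
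\[
  \size{x^2+\omega y^2+(M-2)\omega^{-1}z^2}<\size x^2.
\]
If $n/M>1$, summing over $\omega$ gives $\size{(n/M)x^2}<\size x^2$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
\emph{Case 1: $M=3$ for some absolute value.} By Lemma \ref{denom}, $\OO$ has a point whose three coordinates $t$ all satisfy $\size t=\size k^{1/3}$ and $3R_t\in J_\lambda[2]$. Thus $Y(2R_t)=\pm t^{\pm1}$. Comparing absolute values in \eqref{add} gives $Y(2R_t)=\pm t$, so one of $\pm t$ is a root of $t^4-kt-1$. If $x^2=y^2=z^2$, then $3+x^4=\pm kx=\pm(x^4-1)$, which is impossible for transcendental $x$. So after a permutation and sign changes, $x$ and $y$ are distinct roots. Then $z$ is one of the other two, and $\OO$ is orbit (5).

\emph{Case 2: $M=4$ for some absolute value.} There is a point with $(j_1,j_2,j_3)=(1,1,2)$, and $y^2\approx-x^2$ by Lemma \ref{first}. By \eqref{add}, a point of order $4$ has $W=0$ or $Y^4=1$. Since $\size{Y(2R_x)}=1<\size\lambda$, the point $2R_x$ is of the second kind. So $x^4-\zeta kx^2-1=0$ with $\zeta^4=1$, and $x^2\approx\zeta k$. The same holds for $y$, necessarily with $-\zeta$ in place of $\zeta$. Thus $x^2$ and $-y^2$ both equal the large root of $w^2-\zeta kw-1$. It follows that $(x,y,0)\in\OO$, and $\OO$ is in row (4).

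\emph{Case 3: $M\le2$ for every absolute value with $\size k>1$.} Let $t\in A$ be smooth. We claim that $Y(4R_t)=0$. Note that $\lambda$ is transcendental over $F_0$, since otherwise the torsion point $R_t$, and hence $k$, would be algebraic.

Take any absolute value with $\size\lambda>1$. If $\size{u(R_t)}\notin\size\varpi^{2\ZZ}$, then $\size\lambda^{-1}<\size t^2<\size\lambda$, so $\size k^2=\size\lambda$ and $\rho(t)=1/2$. In either case $v(4R_t)$ is represented by a unit, hence by a root of unity. Thus $\size{Y(4R_t)}<1$, and the order of $4R_t$ is nonzero in $F_0$. Next take an absolute value with $\size\lambda\le1$. If $\size{Y(4R_t)}>1$, then a translate of $4R_t$ by a $2$-torsion point has $0<\size Y<1$ and $W\approx1$. It is a nonzero point of the formal group defined by \eqref{add}, which has no torsion of order nonzero in $F_0$. This is a contradiction. So $Y(4R_t)$ is integral everywhere and small somewhere, which proves the claim.

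By \eqref{add}, either $t^4=1$ or $W(2R_t)=0$. Substituting $Y(2R_t)^2=k^2/(\xi^2-4)$ in $Y^2+Y^{-2}=\lambda$ turns the second condition into the square of \eqref{T}. Hence
\[
  A\subset\{0,\infty,\pm1,\pm i\}\cup T\cup S,\qquad\text{where } S=\{t:\xi(t)=k^2/4\pm2\}.
\]
When $\size k>1$, every element of $S$ is $\approx\pm k/2$ or $\approx\pm2/k$, and the two roots of \eqref{T} have absolute values $\size k^{\pm2}$.

Suppose that $A$ contains a fourth root of unity. Multiplying all coordinates by $i$ is an isomorphism $\WW_k\to\WW_{-ik}$ that respects $\Gamma$ and the table. So we may assume that $(1,y,z)\in\OO$, where $(y^2+1)(z^2+1)=kyz$. If $y$ or $z$ lies in $\{0,\infty,\pm i\}$, in $\{\pm1\}$, or in $T$, then $\OO$ is in row (2), (3), or (6) respectively. They cannot both lie in $S$, since $(\xi(y)+2)(\xi(z)+2)=k^2$.

Assume now that $A$ contains no fourth root of unity. If $x\in A\cap T$, choose an absolute value with $\size{\xi(x)}<1$. Then $\size k>1$, $\size x=1$ and $M=2$. Lemma \ref{denom}(a) gives a point $(x,y,z)\in\OO$ with $\size y=1$. This forces $\xi(y)=\xi(x)$, so using $s_x$ and $r_x$ we may take $y=x$. Both roots of $\xi(x)z^2-kz+2$ then lie in $A$. Their sum has absolute value $\size k^3$, whereas the finite elements of $A$ have absolute value at most $\size k$. Hence $A\cap T$ is empty.

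If $0\in A$, then $\OO$ contains a point $(0,y,iy)$. As $\xi(iy)=-\xi(y)$, we have $y\notin S$, and $\OO$ is orbit (1). Finally suppose that $A\subset S$. Fix an absolute value with $\size k>1$, and use reciprocations to find a point with $\size x,\size y<1$. The two values of its third coordinate satisfy $z+z'\approx\pm4/k$ and $zz'\approx8/k^2$. So both are $\approx\pm2/k$, with the same sign. But then $zz'\approx4/k^2$, a contradiction.
\end{proof}

\begin{lem}\label{small}
There is an absolute constant $c_0$ with the following property. Let $N\ge2$. For all but $N^{c_0}$ values $k\in\FF_q^\times$, every orbit in $\WW_k(\FF_q)$ with $h\le N$ on $A$ is contained in $\E_k$.
\end{lem}

\begin{proof}
By the division polynomials, the pairs $(k,t)$ with $h(t)\le N$ lie on a curve in $\GG_m\times\PP^1$ of degree $N^{O(1)}$. Remove its vertical components, and discard the values of $k$ below them. Let $Z$ be the set of $(k,x,y,z)$ in the total space of the family such that $(k,x)$, $(k,y)$ and $(k,z)$ lie on the remaining curve. It is finite over $\GG_m$, and by B\'ezout's theorem its geometric components have total degree $N^{O(1)}$. Discard the values of $k$ below its isolated points. For each curve $D\subset Z$ and each of the given generators $g$ of $\Gamma$ with $g(D)\not\subset Z$, discard also the values below $g(D)\cap Z$. We have discarded $N^{O(1)}$ values in all.

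Let $\OO$ be an orbit as in the statement, for a remaining $k$. If a component $D$ of $Z$ meets $\OO$, then $g(D)$ meets $\OO\subset Z$, so $g(D)\subset Z$. Thus $\Gamma$ permutes the finitely many components that meet $\OO$. Their generic fibers are described by Theorem \ref{finite}, and specializing gives $\OO\subset\E_k$.
\end{proof}

\subsection{Averaging over the parameter}

Count elliptic curves over $\FF_q$ up to isomorphism with weight $1/\size{\Aut E}$. The total weight is $q$. The curves with $(\ZZ/d)^2\subset E(\FF_q)$ have weight $0$ unless $d\mid q-1$ and $d\le\sqrt q+1$, in which case their weight is
\begin{equation}\label{howe}
  \frac{q}{\size{\mathrm{SL}_2(\ZZ/d)}}+O(\sqrt q).
\end{equation}
This is the Weil bound for the modular curve $X(d)$; see \cite{Howe}. If $E(\FF_q)\cong\ZZ/d\times\ZZ/d'$ with $d\mid d'$, then each $m\mid d'$ is the order of at most $dm$ points, so $\sum_P1/\ord P\ll dq^\epsilon$. With \eqref{howe} and the divisor bound, this gives
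\begin{equation}\label{mean}
  \sum_E\sum_{P\in E(\FF_q)}\frac1{\ord P}\ll q^{1+\epsilon}.
\end{equation}
Each $E$ is isomorphic to at most six curves $J_\lambda$, so $\sum_k\sum_t1/h(t)\ll q^{1+\epsilon}$. Hence for any $K\ge1$, all but $O(q^{1+\epsilon}/K)$ values of $k$ satisfy
\begin{equation}\label{few}
  \size{\{t\in\PP^1(\FF_q):h(t)\le n\}}\le Kn\qquad\text{for every } n>0.
\end{equation}

The next lemma is a second moment estimate. It rests on character sums for Lang torsors, as in \cite{KS}.

\begin{lem}\label{cover}
For $1\le j\le m$, let $E_j$ be an elliptic curve and $\phi_j\colon E_j\to\PP^1$ a separable map of degree at most $4$, both over $\FF_q$. Suppose that each branch locus meets at most $12$ of the others. Let $B_j\subset E_j(\FF_q)$ have at least $b$ elements, and let its indicator function be a signed sum of the indicators of at most $L$ cosets of subgroups. Then all but
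\[
  O\!\left(\frac{L^2q^{5/2}}{b^2}+\frac{q^2}{mb}\right)
\]
points of $\PP^1(\FF_q)$ equal $\phi_j(P)$ for at least $mb/(2q+2)$ pairs $(j,P)$ with $P\in B_j$.
\end{lem}

\begin{proof}
Let $\nu_j$ be the image under $\phi_j$ of the uniform probability measure on $B_j$. Suppose that $\phi_j$ and $\phi_l$ have disjoint branch loci. Then their fiber product $C\subset E_j\times E_l$ is a smooth ample divisor of bounded genus. Its preimage under the Lang isogeny is also smooth and ample, hence geometrically irreducible. By the Weil bound, $\size{C(\FF_q)}=q+O(\sqrt q)$, and every nontrivial character of $(E_j\times E_l)(\FF_q)$ has sum $O(\sqrt q)$ over $C(\FF_q)$. Expanding in characters, we see that a product of two cosets $H\times H'$ contains $\size H\size{H'}/(q+1)+O(\sqrt q)$ points of $C$. Therefore
\[
  \sum_y\nu_j(y)\nu_l(y)=\frac1{q+1}+O\!\left(\frac{L^2\sqrt q}{b^2}\right).
\]
For the other $O(m)$ pairs $(j,l)$ this sum is at most $4/b$. So $\nu=\frac1m\sum\nu_j$ satisfies
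\[
  \sum_y\left(\nu(y)-\frac1{q+1}\right)^2\ll\frac{L^2\sqrt q}{b^2}+\frac1{mb},
\]
and $\nu(y)\ge1/(2q+2)$ outside a set of the stated size.
\end{proof}

Call a smooth $t\in\FF_q$ \emph{full} if $H_t=J_\lambda(\FF_q)$. In this case $C_t(\FF_q)$ lies in one orbit.

\begin{lem}\label{full}
For all but $O(q^{3/4})$ values $k\in\FF_q^\times$, at least $q^{0.99}$ values of $t$ are full.
\end{lem}

\begin{proof}
We may take $q$ large. The group $J_\lambda(\FF_q)/J_\lambda[2]$ is cyclic unless $J_\lambda(\FF_q)$ contains $(\ZZ/d)^2$ for $d=4$ or an odd prime $d\mid q-1$. By \eqref{howe}, each such $d$ excludes at most $12q/\size{\mathrm{SL}_2(\ZZ/d)}+O(\sqrt q)$ values of $\lambda$. Since
\[
  \frac{12}{48}+\sum_{d\ge3\text{ odd}}\frac{12}{d^3-d}<0.94,
\]
at least $q/20$ values remain. For these, let $B_\lambda$ be the set of points that generate the cyclic quotient. It has $\gg q^{1-\epsilon}$ elements, and by M\"obius inversion its indicator is a signed sum of $O(q^\epsilon)$ indicators of subgroups.

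The map $2W/Y\colon J_\lambda\to\PP^1$ has degree $4$, and is branched only over values $k$ with $k^2/4+\lambda=\pm2$. So Lemma \ref{cover} applies. It shows that all but $O(q^{1/2+4\epsilon})$ values of $k$ come from $\gg q^{1-\epsilon}$ pairs $(\lambda,R)$ with $R\in B_\lambda$. For $k\ne0,\infty$, these pairs give distinct full values $t=Y(R)$.
\end{proof}

\subsection{Intermediate orbits}

Given a parameter $K\ge2$, write $f\lesssim g$ for $f\le K^{O(1)}g$. We use the Balog--Szemer\'edi--Gowers theorem, the Pl\"unnecke--Ruzsa inequalities, and the following form of the sum-product theorem \cite[Theorem 2.55]{TV}. If $\Lambda$ is a finite subset of a field with $\size{\Lambda+\Lambda},\size{\Lambda\cdot\Lambda}\lesssim\size\Lambda$, then either $\size\Lambda\lesssim1$, or all but $K^{O(1)}$ elements of $\Lambda$ lie in a dilate of a subfield of size $\lesssim\size\Lambda$.

The next lemma is the incidence argument of Bourgain, Katz and Tao \cite{BKT}, arranged so as to keep track of the subfield.

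\begin{lem}\label{incidence}
Let $N$ exceed a sufficiently large absolute power of $K$. In $\PP^2(\FF_q)$, take a set $\Pi$ of $\lesssim N^2$ points and a set $\mathcal L$ of lines with $N^2\lesssim\size{\mathcal L}\lesssim N^2$. For each $\ell\in\mathcal L$, let $\Pi_\ell\subset\Pi\cap\ell$ satisfy $N\lesssim\size{\Pi_\ell}\le N$. Then there are a subfield $\FF_r$ with $r\lesssim N$, a line $\ell\in\mathcal L$, and an isomorphism $\ell\to\PP^1$ that takes $\gtrsim N$ points of $\Pi_\ell$ into $\FF_r$.
\end{lem}

\begin{proof}
Count only the incidences $p\in\Pi_\ell$; there are $\gtrsim N^3$. Each point has $\lesssim N$ of them, because the lines through it are otherwise disjoint. Repeatedly delete the points and lines that have less than a quarter of the original average number of incidences. Half of the incidences survive, so $\gtrsim N^2$ points survive, and each is joined to $\gtrsim N^2$ others. By Cauchy--Schwarz, two distinct points have $\gtrsim N^2$ common neighbors. At most $N$ of these lie on the line through the two points. Send the two points to infinity along the coordinate axes. We obtain $\gtrsim N^2$ points inside a grid $U\times V\subset\FF_q^2$ with $\size U,\size V\lesssim N$, having $\gtrsim N^3$ incidences with nonvertical lines.

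For such a line, let $U_\ell\subset U$ be the set of abscissas of these incidences. By H\"older's inequality, $\sum\size{U_\ell}^3\gtrsim N^5$. So there are two abscissas, which we normalize to be $0$ and $1$, and $\gtrsim N$ further abscissas $x$, each of which satisfies $\{0,1,x\}\subset U_\ell$ for $\gtrsim N^2$ lines. Put $\beta=x/(1-x)$. For each such $x$, there are $\gtrsim N^2$ pairs $(v,v')\in V^2$ with $v+\beta v'\in(1-x)^{-1}V$.

For sets of size $\gtrsim N$, write $Z\sim Z'$ if $\size{Z+Z'}\lesssim N$. By Ruzsa's inequality, this relation is transitive along chains of bounded length. The Balog--Szemer\'edi--Gowers theorem gives $V_\beta,V'_\beta\subset V$ with $V_\beta\sim\beta V'_\beta$. Apply Cauchy--Schwarz to the sets $V_\beta\times V'_\beta\subset V^2$. We find $\beta_0$ such that, for $\gtrsim N$ values of $\beta$, both $V_\beta\cap V_{\beta_0}$ and $V'_\beta\cap V'_{\beta_0}$ have size $\gtrsim N$. Passing through these intersections gives, with $Z=V_{\beta_0}$,
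\[
  Z\sim V_\beta\sim\beta V'_\beta\sim\beta V'_{\beta_0}\sim(\beta/\beta_0)Z.
\]
Let $\Lambda$ be the set of these ratios $\beta/\beta_0$. By the Pl\"unnecke--Ruzsa inequalities, $\size{Z+\gamma Z}\lesssim N$ for every $\gamma$ in $\Lambda+\Lambda$ or $\Lambda\cdot\Lambda$. For each such $\gamma\ne0$, the equation $z_1-z_2=\gamma(z_3-z_4)\ne0$ has $\gtrsim N^3$ solutions in $Z$. A solution determines $\gamma$, so there are $\lesssim N$ such $\gamma$.

By the sum-product theorem, $\gtrsim N$ elements of $\Lambda$ lie in some $c\FF_r$ with $r\lesssim N$. Each of the corresponding abscissas lies in $\gtrsim N^2$ sets $U_\ell$, so one $U_\ell$ contains $\gtrsim N$ of them. On this line, take the coordinate $x/\big(c\beta_0(1-x)\big)$.
\end{proof}

For a subfield $\FF_r$, let $\Phi\colon J_\lambda\to J_{\lambda^r}$ be the $r$-power Frobenius map. Call a pair $(\lambda,R)$ \emph{$(r,B)$-special} if
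\[
  (a\Phi-\psi)(mR)=0
\]
for some positive integers $a\le8$, $m\le B$ and some isogeny $\psi\colon J_\lambda\to J_{\lambda^r}$ of degree at most $64$.

\begin{lem}\label{special}
\begin{enumerate}[$($a$)$]
\item For $r$ larger than an absolute constant $r_0$, there are $O(B^3r^2)$ pairs that are $(r,B)$-special.
\item Let $N$ exceed a sufficiently large absolute power of $K$. Let $H\subset J_\lambda(\overline\FF_q)$ be a subgroup of order at most $N$, and let $\phi\colon J_\lambda\to\PP^1$ have degree $8$. If $\phi$ takes $\gtrsim N$ points of a coset of $H$ into $\FF_r$, then $(\lambda,R)$ is $(r,K^{O(1)})$-special for every $R\in H$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $j=j(J_\lambda)$, then $(j,j^r)$ is a zero of a modular polynomial of level at most $64$. For large $r$ this is a nonzero equation of degree $O(r)$ in $j$, so there are $O(r)$ choices of $\lambda$. There are $O(1)$ choices of $\psi$, since the degree is a positive definite integral form on a lattice of rank at most $4$. Finally $m(a\Phi-\psi)$ is nonzero for $r>64$, and has degree $O(m^2r)$. Sum over $m$.

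(b) Let $\phi'\colon J_{\lambda^r}\to\PP^1$ be obtained by raising the coefficients of $\phi$ to the $r$th power. If $\phi(P)\in\FF_r$, then $(P,\Phi P)$ lies on the curve $\phi(P)=\phi'(P')$ in $J_\lambda\times J_{\lambda^r}$. This curve has self-intersection $128$ and at most $8$ components. So some component $C$, with $0\le C^2\le128$, contains $(P,\Phi P)$ for all $P$ in a subset $U$ of the coset with $\size U\gtrsim N$.

Let $H_0$ be the group of $Q\in H$ such that translation by $(Q,\Phi Q)$ preserves $C$. For $Q\notin H_0$ we have $\size{U\cap(U+Q)}\le C^2$. Hence $\size U^2\le128N+\size{H_0}\size U$, and $\size{H_0}\gtrsim N$. If $C^2>0$, then $C$ is ample and is preserved by at most $(C^2/2)^2$ translations, which is too few. So $C^2=0$, and $C$ is a translate of an elliptic subcurve $C_0$. This subcurve contains $(Q,\Phi Q)$ for all $Q\in H_0$, and its two projections $\pi_1,\pi_2$ are isogenies of degree at most $8$. Take $a=\deg\pi_1$, $\psi=\pi_2\circ\hat\pi_1$ and $m=[H:H_0]\lesssim1$.
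\end{proof}

\subsection{Proof of Theorem \ref{main}}

Put $c=1/(2c_0)$, $K=q^\eta$ and $B=K^{c_1}$. Here $c_1$ is a large absolute constant, and $\eta>0$ is then chosen small in terms of $c$ and $c_1$. We may take $q$ large. Discard the following values of $k$:
\begin{itemize}
\item the $O(q^{1-\eta/2})$ values for which \eqref{few} fails;
\item the $O(q^{3/4})$ values excluded by Lemma \ref{full}, or by Lemma \ref{small} with $N=q^c$;
\item those for which there is a proper subfield $\FF_r$ with $r>r_0$ such that $(\lambda(t),R_t)$ is $(r,B)$-special for more than $\sqrt r$ values of $t$.
\end{itemize}
A pair $(\lambda,R)$ determines $k$, and $r\le\sqrt q$. So by Lemma \ref{special}(a), the last class has $O(B^3q^{3/4})$ members. In all we have discarded $O(q^{1-\eta/2})$ values.

Fix a remaining $k$ and an orbit $\OO\subset\WW_k(\FF_q)\setminus\E_k$. Let $N$ be the maximum of $h$ on $A$. Then $N>q^c$, and $N/2\le\size A\le KN$ by \eqref{few}. Again by \eqref{few}, the set
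\[
  A'=\{t\in A:h(t)>N/4K\}
\]
has at least $N/4$ elements, all of them smooth. For each $t\in A'$, choose a coset of $H_t$ in $\OO\cap C_t$.

Suppose first that $N\le q^{7/8}$. Remove from $A'$ the values that are $(r,B)$-special for some subfield with $r_0<r\le BN$. Such a subfield is proper, so we remove $O(\sqrt{BN})$ values, and at least $N/8$ remain. Consider the finite morphism of degree $8$
\[
  \pi\colon\PP^1\times\PP^1\to\PP^2,\qquad (y,y')\mapsto[1+y^2y'^2:y^2+y'^2:yy'],
\]
and put $\Pi=\pi(A\times A)$, so that $\size\Pi\le K^2N^2$.

Take a remaining $t$, and a point $Q=(a,b)\in H_t$ other than the eight with $a\in\{0,\infty\}$ or $b=0$. Apply \eqref{iso} with $(a,2b/a)$ in place of $(t,k)$, which does not change $\lambda$. It shows that $P\mapsto(-iY(P),-iY(P+Q))$ maps $J_\lambda$ isomorphically onto the curve
\[
  a^2(1+y^2y'^2)+(y^2+y'^2)-2byy'=0.
\]
This curve is the preimage under $\pi$ of a line $\ell$, so we obtain a map $\phi\colon J_\lambda\to\ell$ of degree $8$. If $P$ lies in the chosen coset, then so does $P+Q$, and hence $\phi(P)\in\Pi$. Let $\Pi_\ell$ be the image of the coset. It has between $N/32K$ and $N$ elements.

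The line $\ell$ determines $a^2$ and $b$, and therefore $\lambda$. So it arises from at most $8$ pairs $(t,Q)$, of which we keep one. We now have $\gtrsim N^2$ lines, and at most $KN^2$. Lemmas \ref{incidence} and \ref{special}(b) show that one of the remaining $t$ is $(r,K^{O(1)})$-special for a subfield with $N\lesssim r\lesssim N$. The exponents here do not depend on $c_1$. Taking $c_1$ larger than them gives a contradiction.

Hence $N>q^{7/8}$. Apply Lemma \ref{cover} to the chosen cosets and the maps $y\colon C_t\to\PP^1$, for all $t\in A'$. The branch loci $y^4+\lambda y^2+1=0$ are disjoint for distinct $\lambda$, and each $\lambda$ comes from at most four values of $t$. We find that $A$ omits only $O(K^2q^{3/4})$ points of $\PP^1(\FF_q)$.

There are at least $q^{0.99}$ full values. So any two orbits outside $\E_k$ meet a common full fiber, and they coincide. The theorem follows with $\delta=\eta/2$. \qed

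\section{General TIK3 surfaces}

When all $27$ coefficients vary, the three fibers through a point are essentially independent. A first moment estimate then disposes of the small and intermediate orbits together.

\begin{thm}\label{general}
Let $q$ be an odd prime power. All but a proportion $O(q^{-1/9})$ of the $(2,2,2)$-forms over $\FF_q$ define a TIK3 surface $\WW$ for which $\langle\sigma_x,\sigma_y,\sigma_z\rangle$ acts transitively on $\WW(\FF_q)$.
\end{thm}

\begin{proof}
Choose the form uniformly at random. Call it \emph{admissible} if $\WW$ contains no line parallel to an axis, and none of its three discriminants vanishes identically on a geometric fiber. These are open conditions of bounded degree, and $\WW_1$ satisfies them. So they hold with probability $1-O(1/q)$.

A random $(2,2)$-form $g$ defines a smooth curve with probability $1-O(1/q)$. The product of its two involutions is then translation by the point $P=L_1-L_2\neq0$ of its Jacobian $E$, where $L_1,L_2$ are the two classes of degree $2$. Conversely, a smooth $(2,2)$-curve with a marked rational point is the same as an elliptic curve $E$ with classes $L_1\neq L_2$ of degree $2$ and a coordinate on each of the two pencils (cf.\ \cite{BH}). Thus each $E$ and each $P\in E(\FF_q)\setminus\{0\}$ account for
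\begin{equation}\label{mass}
  (q-1)\size{\mathrm{PGL}_2(\FF_q)}^2/\size{\Aut E}\asymp q^7
\end{equation}
of the $q^9$ forms. Put $w(g)=1/\ord P$ if the curve is smooth, and $w(g)=1$ otherwise. By \eqref{mean}, $\Ex[w]\ll q^{-1+\epsilon}$. For $Q\in\WW(\FF_q)$, let $w(Q)$ be the product of the values of $w$ on the three fibers through $Q$.

\begin{lem}
The sum $\sum_{Q\in\WW(\FF_q)}w(Q)$, taken to be $0$ for inadmissible forms, has expectation $O(q^{-1+\epsilon})$.
\end{lem}

\begin{proof}
Fix $Q\in(\PP^1)^3(\FF_q)$, and condition on the restrictions of the form to the three lines through $Q$ parallel to the axes. We need only consider the case in which each restriction is nonzero and has a simple or double zero at $Q$. This happens with exactly $j$ double zeros with probability $O(q^{-1-j})$. Each of the three fibers through $Q$ has four coefficients still free, and these sets of coefficients are disjoint. So the three fibers are conditionally independent.

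We claim that the conditional expectation of $w$ on a fiber is $O(q^{-1+\epsilon})$, unless both of its lines carry double zeros. Scalings and changes of coordinates fixing $Q$ act transitively on the pairs of restrictions of type (simple, simple), and on those of type (simple, double). So the conditional expectation depends only on the type. It equals $\Ex[wn]/\Ex[n]$, where $n(g)$ is the number of rational points of that type on $g=0$. For the first type, $n\le2(q+1)$ and $\Ex[n]\asymp q$. For the second, $\Ex[n]\asymp1$, and $n\le4$ unless the discriminant of $g$ vanishes identically. That event has probability $O(q^{-2})$, since the restrictions of $g$ to two parallel lines are independent, and on it $n\le q+1$. The claim follows in both cases.

For $j=0,1,2,3$, the claim applies to $3,3,2,0$ fibers respectively. In every case the contribution of $Q$ is $O(q^{-4+3\epsilon})$. Sum over $Q$.
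\end{proof}

Let $K=q^{0.12}$. With probability $1-O(q^{-1/9})$, the form is admissible and the following hold:
\begin{enumerate}[(i)]
\item $\sum_Qw(Q)\le K/q$;
\item in each direction, the sum of $w$ over the $q+1$ fibers is at most $K$;
\item at least $q^{0.99}$ fibers $x=t$ are smooth and have $P$ generating $E(\FF_q)$.
\end{enumerate}
Indeed, (i) and (ii) follow from Markov's inequality. By \eqref{howe}, a positive proportion of the groups $E(\FF_q)$ are cyclic. So by \eqref{mass}, each fiber has the property in (iii) with probability $\gg q^{-\epsilon}$. Parallel fibers are pairwise independent, and (iii) follows from Chebyshev's inequality.

Let $\OO$ be any orbit. Write $n_x(Q)$, $n_y(Q)$, $n_z(Q)$ for the lengths of the cycles of $\sigma_y\sigma_z$, $\sigma_z\sigma_x$, $\sigma_x\sigma_y$ through $Q$, and let $N$ be the largest of these on $\OO$. Say that $N$ is attained by $n_x$. That cycle meets at least $N/2$ fibers $y=t$, so $\OO$ contains at least $N/2$ cycles of $\sigma_z\sigma_x$. Hence
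\[
  \frac Kq\ge\sum_{Q\in\OO}\frac1{n_x(Q)n_y(Q)n_z(Q)}\ge\frac1{N^2}\sum_{Q\in\OO}\frac1{n_y(Q)}\ge\frac1{2N}.
\]
Thus in some direction $\OO$ meets at least $q/4K$ fibers. By (ii), at least $q/8K$ of these are smooth with $\ord P\ge q/8K^2$. In each of them $\OO$ contains a coset of $\langle P\rangle$.

Project these cosets to either of the other two coordinates. Each projection has four branch points, and by admissibility each point is a branch point for at most four fibers. So Lemma \ref{cover} shows that $\OO$ meets all but $O(K^4q^{1/2})=O(q^{0.98})$ fibers in each of the other two directions. Repeating the argument from one of these gives the same conclusion in all three. By (iii), any two orbits therefore meet a common fiber whose rational points form a single cycle, and so they coincide.
\end{proof}

\end{document}
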